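# Intersection cohomology of GIT quotients without a balancing condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kiem identified the intersection cohomology of a GIT quotient $M/\!/G$, with its pairing, with an explicit subspace of $H^*_G(M^{ss})$, assuming that the action is weakly balanced and has a stable point. We remove both assumptions. To do so, we determine all supports and multiplicities in the decomposition theorem for $[M^{ss}/G]\to M/\!/G$, with no symmetry hypothesis on the weights. We also show that $IH^*(M/\!/G)$ is given by a closed formula involving only the graded ring $H^*_G(M^{ss})$ and the polarization class.

## 1. Introduction

Let $G$ be a connected complex reductive group. Let $Y$ be a smooth connected quasi-projective $G$-variety with a good quotient $\pi:Y\to X$, and put $d=\dim X$. The main case is $Y=M^{ss}$ and $X=M/\!/G$, with $M$ smooth and projective. A point is *stable* if its orbit is closed and its stabilizer is finite. Dimensions are complex and coefficients are rational.

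Write $K=K(Y,G)$ for the derived direct image of $\mathbb Q$ under $[Y/G]\to X$, and put
$$R=H^*(X,K)=H^*_G(Y).$$
The complex $IC_Z(\mathcal L)$ is normalized to equal $\mathcal L$, in degree $0$, on a dense open subset of $Z$. If $X$ is projective, $[pt]$ denotes the point class in $H^{2d}(X)$, and also its images in $IH^{2d}(X)$ and $R^{2d}$.

### 1.1. Previous results

**General actions.** Kirwan [Kir1, Kir2] computes the intersection Betti numbers of $M/\!/G$ by a sequence of blow-ups. Woolf [Wo] shows that $IH^*(X)$ is a non-canonical summand of $R$. Kinjo [Kin] proves that $K$ satisfies the decomposition theorem. These results give no equations for $IH^*(X)$ inside $R$ and no formula for the other summands of $K$. Circle actions are understood through small resolutions [LT].

**Balanced actions.** Suppose there is a stable point. For *almost balanced* actions, Kiem [Kie, Theorem 5.3] constructs an embedding $\phi:IH^*(X)\to R$ with $\phi(a)\phi(b)=\langle a,b\rangle[pt]$ in complementary degrees. For the smaller class of *weakly balanced* actions, his main theorem [Kie, Theorem 7.7] describes the image by degree bounds along fixed loci, over every open subset of $X$. The extensions and applications in [KW], [JKKW] and [BK, §2] retain a balancing hypothesis.

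**Symmetric stacks.** An explicit decomposition of $K$ is known when the tangent representations at closed points are self-dual. This is due to Meinhardt–Reineke for quivers [MR], and in general to Hennecart [He], Bu–Davison–Ibáñez Núñez–Kinjo–Pădurariu [BDIKP] and Hennecart–Kinjo [HK]. In [BDIKP, §1.1] the authors ask for an explicit decomposition for arbitrary smooth stacks with good moduli spaces. They suggest that, without symmetry, Kirwan's blow-up procedure might be the best possible answer.

We prove a form of Kiem's theorem for every action, and answer this question for the quotient stacks $[Y/G]$.

### 1.2. Faces and their ideals

A **face** is a pair $\alpha=(T,F)$, where $T\subset G$ is a torus and $F$ is a connected component of $Y^T$ containing a stable point for $L/T$. Here $L=Z_G(T)$. The face is *nontrivial* if $T\ne1$. The pair $(F,L/T)$ again satisfies our standing assumptions. We use the following notation.

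* $X_\alpha=F/\!/L$. The natural map $g_\alpha:X_\alpha\to X$ is finite, with image $Z_\alpha$. Put $d_\alpha=\dim X_\alpha$ and $c_\alpha=d-d_\alpha$.
* $K_\alpha=K(F,L/T)$ and $R_\alpha=H^*_{L/T}(F)$.
* $A_\alpha=H^*(BT)$, the polynomial ring on the characters of $T$, which have degree $2$.
* $\Gamma_\alpha=\{n\in N_G(T):nF=F\}/L$. This finite group acts on $A_\alpha$ and on $X_\alpha$. Let $\Gamma^0_\alpha$ be the kernel of its action on $X_\alpha$.

Let $y\in F$. A cocharacter $\lambda$ of $T$ is *generic* if it pairs nontrivially with all nonzero weights of $T_yY$ and $\mathfrak g$. For a $T$-module $E$, let $e(E^{\lambda<0})\in A_\alpha$ be the product, with multiplicities, of the weights that are negative on $\lambda$. The rational function
$$e_\lambda=\frac{e\big((T_yY)^{\lambda<0}\big)}{e(\mathfrak g^{\lambda<0})}$$
is independent of $y$. Define $I_\alpha=\bigoplus_{m>0}I^m_\alpha$ to be the positive-degree part of the span of the sums
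$$\sum_{w\in\Gamma^0_\alpha}w(f\,e_\lambda),\qquad f\in A_\alpha,\quad\lambda\text{ generic}.\tag{1}$$
These sums are polynomials (Lemma 4), so $I_\alpha$ is a $\Gamma_\alpha$-stable graded ideal of $A_\alpha^{\Gamma^0_\alpha}$. In each degree it is computed from the weights by finite linear algebra.

### 1.3. New results

**Theorem A.** *For every $(Y,G)$ as above,*
$$K\;\cong\;IC_X\oplus\bigoplus_\alpha\big(g_{\alpha*}IC_{X_\alpha}\otimes I_\alpha\big)^{\Gamma_\alpha},$$
*where $\alpha$ runs over the finitely many conjugacy classes of nontrivial faces. In particular,*
$$H^*_G(Y)\;\cong\;IH^*(X)\oplus\bigoplus_\alpha\big(IH^*(X_\alpha)\otimes I_\alpha\big)^{\Gamma_\alpha}.$$

Now let $X$ be projective. To single out a copy of $IH^*(X)$ in $R$, we make two choices.

1. Choose a Weyl-invariant positive definite rational form on the cocharacters of a maximal torus of $G$. For each face it gives an isomorphism $H^*_L(F)\cong R_\alpha\otimes A_\alpha$ (see §3), hence a restriction map $a\mapsto a|_\alpha\in R_\alpha\otimes A_\alpha$. It also gives an inner product on the symmetric algebra $A_\alpha$, hence a graded orthogonal complement $I_\alpha^\perp\subset A_\alpha$.

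2. For each nontrivial face choose a linear form $\int_\alpha:R_\alpha^{2d_\alpha}\to\mathbb Q$ with $\int_\alpha[pt]=1$, compatibly with conjugation by $G$. Extend it by zero in other degrees, and then $A_\alpha$-linearly. Such systems exist (see §4), and any of them will do. These forms are generalized intersection pairings in the sense of [BK].

Both choices are inherited by each $(F,L/T)$. By induction on $\dim G$, define
$$V(Y,G)=\Big\{a\in R\;:\;\int_\alpha a|_\alpha\cdot v\in I_\alpha^\perp\ \text{ for all nontrivial }\alpha=(T,F)\text{ and all }v\in V(F,L/T)\Big\}.$$

**Theorem B.** *Let $X$ be projective. The choices determine a split injection $\phi:IC_X\to K$ with $\phi(1)=1$ and the following properties.*

1. *$\phi$ maps $IH^*(X)$ isomorphically onto $V(Y,G)$.*
2. *$\phi(a)\phi(b)=\langle a,b\rangle[pt]$ whenever $\deg a+\deg b=2d$.*
3. *For every open $U\subset X$, $\phi$ maps $IH^*(U)$ isomorphically onto the space of $a\in H^*_G(\pi^{-1}U)$ such that*
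$$\int_\alpha a|_\alpha\cdot\phi_\alpha(u)\in I_\alpha^\perp\quad\text{for all nontrivial }\alpha\text{ and all }u\in IH^*_c(g_\alpha^{-1}U).$$
*Here $\phi_\alpha$ is the morphism attached to $(F,L/T)$, and the integrand is extended by zero.*

Neither a balancing condition nor a stable point is assumed. Under Kiem's hypotheses, $\phi$ is his embedding and $V(Y,G)$ is his subspace (Corollary 7).

The last theorem involves no choices and no fixed loci. Let $\ell\in R^2$ be the pullback of an ample class on $X$. For $Y=M^{ss}$ one may take $\ell=c_1^G(\mathcal O(1))$. Put
$$P=\sum_{k\ge0}\mathbb Q[\ell]\cdot\ker\big(\ell^{k+1}:R^{d-k}\to R^{d+k+2}\big),$$
$$W^i=\{a\in P^i:a\,P^{2d-i}\subset\mathbb Q\,\ell^d\},\qquad J^i=\{a\in P^i:a\,P^{2d-i}=0\}.$$

**Theorem C.** *Let $X$ be projective. Then $W=V(Y,G)\oplus J$, and the resulting isomorphism*
$$IH^*(X)\cong W/J$$
*is independent of the choices. For $a,b\in W$ of complementary degrees, $ab=\langle\bar a,\bar b\rangle[pt]$.*

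The class $\ell^d$ is a positive multiple of $[pt]\neq0$, and $\ell^{d+1}=0$. So the pair $(R,\ell)$ alone determines $IH^*(X)$, its Lefschetz operator, and its intersection form up to a positive scalar.

**Sources of ideas.** Imposing conditions along fixed loci is Kiem's idea. Our faces correspond to the special faces that contribute in [BDIKP]. The sums (1) are shuffle formulas of the kind used in [KS, He]. Two further ideas come from de Cataldo–Migliorini [dCM]: reading multiplicities from the map from costalks to stalks, and reading the perverse filtration from an ample class. The latter is applied to moduli of bundles in [FT].

## 2. Results we use

**(F1) Luna's slice theorem** [Lu1]. Let $Gy$ be a closed orbit, $x=\pi(y)$ and $H=G_y$. Then $H$ is reductive. Write
$$T_yY\cong\mathfrak g/\mathfrak h\oplus N_0\oplus N\tag{2}$$
as $H$-modules, with $N_0$ trivial and $N^H=0$. Over an analytic neighbourhood of $x$, the map $[Y/G]\to X$ is isomorphic to $N_0\times[N/H]\to N_0\times N/\!/H$ near the origin. The conjugacy classes of stabilizers of closed orbits define a finite algebraic stratification of $X$. The stratum through $x$ corresponds to $N_0\times0$.

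It follows that restriction to $y$ is a ring isomorphism
$$\mathcal H^*(K)_x\cong H^*(BH)=H^*(BT)^{N_H(T)},\tag{3}$$
where $T$ is a maximal torus of $H$.

**(F2) Fixed loci** [Lu2]. For a torus $T$ with centralizer $L$, the map $Y^T/\!/L\to X$ is finite. A point of $Y^T$ has closed $L$-orbit if and only if it has closed $G$-orbit. Luna states this for affine varieties and for $N_G(T)$. Our version follows because $\pi$ is affine and $L$ has finite index in $N_G(T)$.

**(F3) Decomposition** [Kin]. The complex $K$ underlies a pure complex of Hodge modules. Hence it is a direct sum of complexes $IC_Z(\mathcal L)[-m]$, with $Z\subset X$ closed and irreducible, $m\ge0$, and finitely many summands for each $m$.

**(F4) Intersection complexes** [BBD]. If $i$ is the inclusion of a stratum of codimension $k>0$ in $Z$, then $i^*IC_Z(\mathcal L)$ lies in degrees $<k$ and $i^!IC_Z(\mathcal L)$ lies in degrees $>k$. Morphisms $IC_Z(\mathcal L)\to IC_Z(\mathcal L')$ correspond to morphisms $\mathcal L\to\mathcal L'$. We also use Verdier duality and hard Lefschetz for intersection cohomology.

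Call $m-\operatorname{codim}_XZ$ the **level** of $IC_Z(\mathcal L)[-m]$. It is the perverse degree minus $d$. There are no nonzero morphisms from such a complex to one of higher level, or to one of the same level with different support.

## 3. Supports and multiplicities

Let $X^s_\alpha\subset X_\alpha$ be the dense open image of the $L/T$-stable points. On it, $K_\alpha$ and $IC_{X_\alpha}$ both equal $\mathbb Q$. Put $S_\alpha=g_\alpha(X_\alpha^s)$.

**Lemma 1.** *There are finitely many conjugacy classes of faces, and the corresponding sets $S_\alpha$ partition $X$. We have $g_\alpha^{-1}(S_\alpha)=X^s_\alpha$, so $S_\alpha$ is open and dense in $Z_\alpha$. In particular, non-conjugate faces have different $Z_\alpha$. The group $\Gamma_\alpha$ is transitive on the fibres of $X_\alpha^s\to S_\alpha$, and the stabilizer of $[y]$ is the image of $N_{G_y}(T)$.*

*Proof.* A torus in a reductive group is maximal exactly when it has finite index in its centralizer. So by (F2), a point $y\in Y^T$ is $L/T$-stable if and only if $Gy$ is closed and $T$ is a maximal torus of $G_y$.

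Given $x\in X$, choose $y$ in the closed orbit over $x$, a maximal torus $T$ of $G_y$, and the component $F$ of $Y^T$ through $y$. This is a face $\alpha$ with $x\in S_\alpha$, and it is the only one up to conjugacy. Finiteness follows from (F1).

A point of $X_\alpha\setminus X^s_\alpha$ gives a closed $G$-orbit whose stabilizer has rank greater than $\dim T$. It therefore does not map to $S_\alpha$. Since $g_\alpha$ is finite, $S_\alpha$ is open in $Z_\alpha$.

Suppose $y$ and $ny$ are stable points of $F$, with $n\in G$. Then $T$ and $n^{-1}Tn$ are maximal tori of $G_y$. After multiplying $n$ on the right by an element of $G_y$, we may assume $n\in N_G(T)$, and then $nF=F$. This proves transitivity. Finally, such an $n$ fixes $[y]$ exactly when $ny\in Ly$, that is, when $n\in L\cdot N_{G_y}(T)$. ∎

**Restriction morphisms.** Fix the invariant form of §1.3. By orthogonal projection of cocharacters, each character of $T$ extends to a rational character of a maximal torus of $L$ that is invariant under the Weyl group of $L$. This defines a $\Gamma_\alpha$-equivariant ring map $A_\alpha\to H^*(BL)$, which is a section of restriction to $BT$.

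The map $[F/L]\to[F/(L/T)]$ has fibre $BT$. The Leray–Hirsch theorem therefore gives a $\Gamma_\alpha$-equivariant isomorphism $K_\alpha\otimes A_\alpha\cong K(F,L)$. Pullback along $[F/L]\to[Y/G]$ now defines
$$\rho_\alpha:K\longrightarrow g_{\alpha*}K_\alpha\otimes A_\alpha .$$
It induces $a\mapsto a|_\alpha$. It is $\Gamma_\alpha$-invariant, because $\Gamma_\alpha$ acts through elements of $G$. At $x\in S_\alpha$, its component at a point $[y]\in g_\alpha^{-1}(x)$ is the injective restriction map $H^*(BG_y)\to H^*(BT)$.

Call a morphism *unital* if it sends $1$ to $1$ in degree-zero cohomology.

**Lemma 2.** *There is a decomposition*
$$K=IC_X\oplus K^+,\qquad K^+=\bigoplus_\alpha\bigoplus_{m>0}C^m_\alpha,\qquad C_\alpha^m=IC_{Z_\alpha}(\mathcal L^m_\alpha)[-m],$$
*where $\alpha$ runs over the classes of nontrivial faces and the inclusion of $IC_X$ is unital.*

*Proof.* Decompose $K$ by (F3). By (3), $\mathcal H^0(K)=\mathbb Q_X$, which is indecomposable. So exactly one summand has $m=0$, and it is $IC_X$. Rescale its inclusion to make it unital.

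Let $C=IC_Z(\mathcal L)[-m]$ be a nonzero summand with $m>0$. Choose $\alpha$ such that $S_\alpha\cap Z$ is dense in $Z$. The morphism $\rho_\alpha$ gives an injection of sheaves
$$0\ne\mathcal H^m(C)|_{S_\alpha}\hookrightarrow g_{\alpha*}\mathbb Q_{X^s_\alpha}\otimes A^m_\alpha .$$
In particular $T\neq1$. Local sections of the target are locally constant functions on open subsets of the irreducible variety $X^s_\alpha$. No nonzero section is supported on a proper Zariski closed subset of $S_\alpha$. Hence $S_\alpha\subset Z$, and $Z=Z_\alpha$. ∎

The multiplicities come from a calculation on the nullcone.

**Lemma 3.** *Let $H$ be reductive, possibly disconnected, with maximal torus $T$. Let $N$ be an $H$-module with $N^T=0$, and let $\mathcal N\subset N$ be its nullcone. The image of*
$$H^*_H(N,N\setminus\mathcal N)\longrightarrow H^*_H(N)\subset H^*(BT)$$
*is spanned by the elements*
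$$\sum_{w\in N_H(T)/T}w\Big(f\,\frac{e(N^{\lambda<0})}{e(\mathfrak h^{\lambda<0})}\Big),\qquad f\in H^*(BT).\tag{4}$$
*Here $\lambda$ runs over the complement of any fixed finite arrangement of rational hyperplanes that contains the weight and root hyperplanes.*

*Proof.* Let $H_\lambda\subset H^\circ$ be the Borel subgroup with Lie algebra $\mathfrak h^{\lambda\ge0}$. The smooth variety $\mathcal N_\lambda=H\times^{H_\lambda}N^{\lambda>0}$ is a subbundle of $H/H_\lambda\times N$, so it is proper over $N$. Its equivariant cohomology is $H^*(BT)$.

Since $N^T=0$, its normal bundle has Euler class $e(N^{\lambda<0})$. The $T$-fixed points of $H/H_\lambda$ are indexed by $N_H(T)/T$, and the tangent space at the base point is $\mathfrak h^{\lambda<0}$. By the localization formula on $H/H_\lambda$, the Gysin map of $\mathcal N_\lambda\to N$ sends $f$ to (4).

By the Hilbert–Mumford criterion, each vector of $\mathcal N$ is $H$-conjugate to a vector in some $N^{\lambda>0}$. This remains true after perturbing $\lambda$ into a chamber. Taking one $\lambda$ in each chamber, we get a proper surjection $q:\coprod_\lambda\mathcal N_\lambda\to\mathcal N$. It remains to show that every class in the image comes from $q$.

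Fix a degree $m$. Approximate $EH$ by a sufficiently connected Stiefel variety $E$, and write $Z_E=Z\times^HE$. By Poincaré duality, the map in the lemma is
$$H^{BM}_k(\mathcal N_E)\longrightarrow H^{BM}_k(N_E),\qquad k=2\dim N_E-m .$$
The source has weights $\ge-k$. The target is pure of weight $-k$, because $H^m(BH)\subset H^m(BT)$ is pure of weight $m$. By strictness, the image equals the image of the weight $-k$ subspace of the source.

A proper surjection from a smooth variety is surjective onto this lowest-weight subspace. For complete varieties this is the dual of [De, Proposition 8.2.5]. The general case follows by compactifying the map, since the localization sequence shows that lowest-weight Borel–Moore classes extend to lowest-weight classes on any compactification. Apply this to $q_E$. ∎

**Lemma 4.** *Let $\alpha$ be a nontrivial face. The sums (1) are polynomials. Fix $m>0$, let $x\in Z_\alpha$ be general, and let $y\in F$ be a stable point over $x$. Then (3) identifies $\mathcal H^m(C^m_\alpha)_x$ with $I^m_\alpha$.*

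*Proof.* Put $H=G_y$ and use the notation of (F1). Since $x$ is general, $Z_\alpha$ lies in a single Luna stratum near $x$. Thus $d_\alpha\le\dim N_0$. Taking $T$-invariants in (2) gives
$$d_\alpha=\dim F-\dim L/T=\dim N_0+\dim N^T .$$
Hence $N^T=0$, and $Z_\alpha=N_0\times0$ near $x$.

Let $i:Z_\alpha\to X$ be the inclusion. By the conical local model, the natural map
$$\mathcal H^m(i^!K)_x\longrightarrow\mathcal H^m(K)_x\tag{5}$$
is the degree $m$ part of the map in Lemma 3.

By (2), $e_\lambda=e(N^{\lambda<0})/e(\mathfrak h^{\lambda<0})$. The stabilizer in $\Gamma_\alpha$ of a general point of $X_\alpha$ is $\Gamma_\alpha^0$. By Lemma 1, this group is the image of $N_H(T)$. So (4) is a positive multiple of (1). Thus the sums (1) are polynomials, and the image of (5) is $I^m_\alpha$.

Now compute (5) on each summand in Lemma 2. Only finitely many summands have cohomology in degree $m$.

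* Those whose support does not contain $Z_\alpha$ vanish near the general point $x$.
* On those whose support strictly contains $Z_\alpha$, the map is zero by the degree bounds in (F4).
* On those with support $Z_\alpha$, the map is an isomorphism. Among them only $C_\alpha^m$ has general stalk in degree $m$.

So the image of (5) is $\mathcal H^m(C^m_\alpha)_x$. ∎

## 4. Proofs of Theorems A and B

Put
$$E^m_\alpha=(g_{\alpha*}IC_{X_\alpha}\otimes I_\alpha^m)^{\Gamma_\alpha},\qquad E_\alpha=\bigoplus_mE_\alpha^m,$$
with $I^m_\alpha$ placed in degree $m$. Since $g_\alpha$ is finite, $E^m_\alpha$ has the form $IC_{Z_\alpha}(\mathcal L)[-m]$. Let $p_\alpha:A_\alpha\to I_\alpha$ be the orthogonal projection, which is $\Gamma_\alpha$-equivariant.

**Proposition 5.** *For each class of nontrivial faces, let $\kappa_\alpha:K_\alpha\to IC_{X_\alpha}$ be a unital $\Gamma_\alpha$-equivariant morphism. Put*
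$$\Phi_\alpha=(g_{\alpha*}\kappa_\alpha\otimes p_\alpha)\circ\rho_\alpha:K\to E_\alpha,\qquad\Phi=(\Phi_\alpha)_\alpha .$$
*Then $\Phi$ restricts to an isomorphism $K^+\to\bigoplus_\alpha E_\alpha$, and $C^m_\alpha\cong E^m_\alpha$. There is a unique unital $\phi:IC_X\to K$ with $\Phi\phi=0$. It is a split injection, and $\phi(IH^*(U))=\ker H^*(U,\Phi)$ for every open $U\subset X$.*

*Proof.* Consider the component $C^m_\alpha\to E^m_\alpha$ at a general point $x\in Z_\alpha$. By Lemma 1, evaluation at one point $[y]$ over $x$ identifies the stalk of $E_\alpha^m$ with $(I^m_\alpha)^{\Gamma^0_\alpha}=I_\alpha^m$. Being unital, $\kappa_\alpha$ is the identity on $X^s_\alpha$. By Lemma 4, the map on stalks is $p_\alpha|_{I^m_\alpha}$, which is the identity. By (F4), $C^m_\alpha\to E^m_\alpha$ is an isomorphism.

Within one level, different summands have different supports. So on each perverse cohomology sheaf, $\Phi|_{K^+}$ is the direct sum of the isomorphisms just found. Hence $\Phi|_{K^+}$ is an isomorphism.

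Since $\operatorname{End}(IC_X)=\mathbb Q$ and $H^0(X,K^+)=0$, the unital morphisms $IC_X\to IC_X\oplus K^+$ are exactly those of the form $(\mathrm{id},\psi)$. The equation $\Phi\phi=0$ has the unique solution $\psi=-(\Phi|_{K^+})^{-1}\Phi|_{IC_X}$. In the decomposition $K=\phi(IC_X)\oplus K^+$, the morphism $\Phi$ is zero on the first summand and invertible on the second. This gives the last assertion. ∎

*Proof of Theorem A.* Lemma 2 for $(F,L/T)$ gives a unital projection $K_\alpha\to IC_{X_\alpha}$. Average it over $\Gamma_\alpha$ and apply Proposition 5. ∎

From now on $X$ is projective. The cup product on $R$ is induced by a morphism $K\otimes K\to K$.

**Lemma 6.**

1. *Let $C$ and $C'$ be shifted intersection complexes on $X$ of level $\le0$. Then $H^{2d}(X,C\otimes C')=0$ unless both have level $0$ and they have the same support.*
2. *Every unital $\phi:IC_X\to K$ satisfies $\phi(a)\phi(b)=\langle a,b\rangle[pt]$ in complementary degrees. Moreover, $[pt]\ne0$ in $R$.*

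*Proof.* Choose an algebraic stratification adapted to $C$ and $C'$, and let $S$ be a stratum of dimension $s$. By (F4), $C|_S$ lies in degrees $\le d-s$. Degree $d-s$ can occur only if $C$ has level $0$ and $S$ is open in its support. The same holds for $C'$. Sheaves on $S$ have no compactly supported cohomology above degree $2s$. So $H^{2d}_c(S,C\otimes C')=0$ unless degree $d-s$ occurs for both complexes. The long exact sequences of the stratification give (1).

For $C=C'=IC_X$, only the open stratum contributes. Hence $H^{2d}(X,IC_X\otimes IC_X)$ has dimension at most one. The intersection pairing factors through this space, and $\langle1,[pt]\rangle=1$. So in this space
$$a\otimes b=\langle a,b\rangle\;1\otimes[pt].$$
Apply $\phi\otimes\phi$ and multiply. Since $\phi$ is $H^*(X)$-linear and unital, $\phi([pt])=[pt]$, and the formula follows. The class $[pt]\in R$ is nonzero because the unital inclusion in Lemma 2 is split. ∎

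**The choices in §1.3.** By Lemma 6, each $R_\alpha^{2d_\alpha}$ has a linear form with value $1$ on $[pt]$. Choose one for a representative of each class of faces, average it over $\Gamma_\alpha$, and transport it by conjugation. This gives a compatible system.

The faces of $(F,L/T)$ are the pairs $(T'/T,F')$, where $(T',F')$ is a face of $(Y,G)$ with $T'\supset T$ and $F'\subset F$. In both descriptions the group acting on $F'$ is $Z_G(T')/T'$. So $(F,L/T)$ inherits a system of linear forms. It inherits an invariant form from the orthogonal complement of the cocharacters of $T$.

*Proof of Theorem B.* We construct $\phi$ by induction on $\dim G$, naturally with respect to isomorphisms of pairs $(Y,G)$ that preserve the choices. If there are no nontrivial faces, then $K=IC_X$ and we take $\phi=\mathrm{id}$.

Let $\alpha$ be a nontrivial face. By induction we have $\phi_\alpha:IC_{X_\alpha}\to K_\alpha$. Elements of $G$ that preserve $\alpha$ act on $(F,L/T)$ and preserve its choices. So $\phi_\alpha$ is $\Gamma_\alpha$-equivariant by naturality.

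Write $\omega$ for the dualizing complex. Verdier duality gives
$$\operatorname{Hom}(K_\alpha,\omega_{X_\alpha}[-2d_\alpha])=(R_\alpha^{2d_\alpha})^*.$$
Let $t_\alpha$ be the morphism corresponding to $\int_\alpha$. By self-duality of $IC_{X_\alpha}$, the composite
$$K_\alpha\otimes IC_{X_\alpha}\xrightarrow{1\otimes\phi_\alpha}K_\alpha\otimes K_\alpha\longrightarrow K_\alpha\xrightarrow{t_\alpha}\omega_{X_\alpha}[-2d_\alpha]$$
is adjoint to a $\Gamma_\alpha$-equivariant morphism $\kappa_\alpha:K_\alpha\to IC_{X_\alpha}$. For every open $U'\subset X_\alpha$ it satisfies
$$\langle\kappa_\alpha(b),u\rangle=\int_\alpha b\cdot\phi_\alpha(u),\qquad b\in H^*(U',K_\alpha),\quad u\in IH^*_c(U').\tag{6}$$
Taking $b=1$ and $u=[pt]$ shows that $\kappa_\alpha$ is unital.

Let $\phi$ be given by Proposition 5. The $\kappa_\alpha$ are compatible with conjugation, so $\phi$ is the unique unital morphism killed by $\Phi_\alpha$ for all nontrivial faces. This characterization is natural, which completes the inductive construction.

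By Proposition 5, a class $a\in H^*_G(\pi^{-1}U)$ lies in $\phi(IH^*(U))$ if and only if $(\kappa_\alpha\otimes p_\alpha)(a|_\alpha)=0$ for every nontrivial $\alpha$. By (6) and Poincaré duality on $g_\alpha^{-1}U$, this means
$$p_\alpha\Big(\int_\alpha a|_\alpha\cdot\phi_\alpha(u)\Big)=0\quad\text{for all }u\in IH_c^*(g_\alpha^{-1}U).$$
This is part 3. For $U=X$, the classes $\phi_\alpha(u)$ run over $V(F,L/T)$ by induction, which gives part 1. Part 2 is Lemma 6. ∎

## 5. Proof of Theorem C

Use the decomposition $K=\phi(IC_X)\oplus\bigoplus C^m_\alpha$, and write $V=\phi(IH^*(X))$. Let $R_-$ be the cohomology of the sum of the $C_\alpha^m$ of negative level. For $c_\alpha>0$, let $D_\alpha=H^*(X,C_\alpha^{c_\alpha})$. The $D_\alpha$ account for all summands of $K^+$ of level $0$.

**Step 1: $P=V\oplus R_-\oplus\bigoplus_\alpha D_\alpha$.**

Multiplication by $\ell$ preserves the cohomology of each summand. By Proposition 5,
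$$H^*(X,C^m_\alpha)\cong(IH^*(X_\alpha)\otimes I^m_\alpha)^{\Gamma_\alpha}.$$
The class $g_\alpha^*\ell$ is ample and $\Gamma_\alpha$-invariant. So the cohomology of a summand of level $\delta$ satisfies hard Lefschetz with middle degree $d+\delta$.

If $\delta>0$, then $\ell^{k+\delta}$ is injective in degree $d-k$, and hence so is $\ell^{k+1}$. Such a summand contributes nothing to $P$.

If $\delta\le0$, the cohomology is generated over $\mathbb Q[\ell]$ by primitive classes. A primitive class of degree $d+\delta-j$, with $j\geq0$, is killed by $\ell^{j+1}$. Its degree is $d-k$ with $k=j-\delta\ge j$, so it lies in $P$. This proves Step 1.

**Step 2: products in total degree $2d$.**

By Lemma 6, $R_-$ annihilates $P$ in this degree, and $V$ and the various $D_\alpha$ annihilate one another. Products within $V$ are given by the nondegenerate intersection form times $[pt]$.

**Step 3: for each nonzero homogeneous $a\in D_\alpha$, there is $b\in D_\alpha$ of complementary degree with $ab\notin\mathbb Q[pt]$.**

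Put $c=c_\alpha>0$ and $C=C^c_\alpha=IC_{Z_\alpha}(\mathcal L)[-c]$. Choose a linear form $\gamma:A^{2c}_\alpha\to\mathbb Q$ such that $\gamma(f^2)>0$ for all nonzero $f\in A_\alpha^c$. A sum of evaluations at sufficiently many general rational points has this property. Extend $\gamma$ by zero to the other degrees, and consider
$$\theta:K\xrightarrow{\rho_\alpha}g_{\alpha*}K_\alpha\otimes A_\alpha\xrightarrow{t_\alpha\otimes\gamma}g_{\alpha*}\omega_{X_\alpha}[-2d]\longrightarrow\omega_{Z_\alpha}[-2d].$$
It induces the linear form $\Theta(r)=\gamma(\int_\alpha r|_\alpha)$ on $R^{2d}$. We have $\Theta([pt])=0$, because $[pt]|_\alpha$ is pulled back from $H^{2d}(X_\alpha)=0$.

Multiplication followed by $\theta$ gives a morphism $C\otimes C\to\omega_{Z_\alpha}[-2d]$. Its adjoint is a morphism
$$IC_{Z_\alpha}(\mathcal L)\longrightarrow IC_{Z_\alpha}(\mathcal L^\vee).\tag{7}$$
Take a general point $x\in Z_\alpha$, so that $Z_\alpha$ is smooth at $x$ and $g_\alpha$ is étale over $x$. Since $\int_\alpha[pt]=1$, the morphism $t_\alpha$ is the identity of $\mathbb Q$ on the smooth part of $X_\alpha^s$. The bilinear form on $\mathcal L_x$ defined by (7) is therefore
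$$(f,f')\longmapsto\sum_{[y]\in g_\alpha^{-1}(x)}\gamma(f_y\,f'_y),$$
where $f\mapsto f_y\in A^c_\alpha$ is the injective restriction map at $y$.

This form is positive definite. Hence (7) is an isomorphism by (F4). By Verdier duality, $(a,b)\mapsto\Theta(ab)$ is a perfect pairing on $D_\alpha$. Since $\Theta([pt])=0$, Step 3 follows.

**Conclusion.** We have $\mathbb Q\ell^d=\mathbb Q[pt]$. By Steps 2 and 3, a class in $P$ lies in $W$ exactly when all its $D_\alpha$-components vanish. So $W=V\oplus R_-$. Step 2 then gives $J=R_-$ and the product formula.

Two unital morphisms $IC_X\to K$ differ by a morphism into $K^+$. By (F4), its only nonzero components lie in summands of negative level. Hence they induce the same map $IH^*(X)\to W/J$. ∎

## 6. Comparison with the balanced and symmetric cases

Assume that $X$ is projective and that $Y$ has a stable point. Then $c_\alpha>0$ for every nontrivial face. In the notation of (F1) and Lemma 3, Kiem's almost balanced condition [Kie, §5.1] says that
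$$2\operatorname{codim}_N\mathcal N>\dim N/\!/H$$
at every closed orbit with $N\ne0$.

Call the action *semibalanced* if $I^m_\alpha=0$ for all $\alpha$ and all $m<c_\alpha$. There is a simple sufficient test. If $e_\lambda$ has degree $2n(\lambda)$, then counting weights gives $n(\lambda)+n(-\lambda)=c_\alpha+\dim T$. So the action is semibalanced if
$$|n(\lambda)-n(-\lambda)|\le\dim T$$
for all faces and all generic $\lambda$.

**Corollary 7.**

1. *If the action is semibalanced, then $\phi$ is the only unital morphism $IC_X\to K$, and $V(Y,G)=W$.*
2. *If $Y=M^{ss}$ is almost balanced, then it is semibalanced, $\phi\otimes\mathbb C$ is Kiem's embedding, and $V(Y,G)=P$. In the weakly balanced case, $V(Y,G)\otimes\mathbb C$ is Kiem's space $V^*_M$.*
3. *If $(Y,G)$ and all its faces $(F,L/T)$ are semibalanced, then*
$$V(Y,G)=\{a\in R:\ a|_\alpha\in R_\alpha\otimes A_\alpha^{<c_\alpha}\text{ for all nontrivial }\alpha\}.$$

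*Proof.* (1) There are no summands of negative level. So $\operatorname{Hom}(IC_X,K^+)=0$ by (F4), and $J=0$.

(2) At a general point of $Z_\alpha$ we have $\dim N/\!/H=c_\alpha$. Also $H^m_H(N,N\setminus\mathcal N)=0$ for $m<2\operatorname{codim}\mathcal N$. By the proof of Lemma 4, $I^m_\alpha=0$ for $m\le c_\alpha$. Thus $P=V(Y,G)$ by Step 1 of §5. Kiem's embedding comes from a unital morphism of complexes [Kie, Remark 5.4], so it equals $\phi\otimes\mathbb C$ by the uniqueness argument in (1). The last statement then follows from [Kie, Theorem 7.7].

(3) The projection $p_\alpha$ kills $A_\alpha^{<c_\alpha}$. So the right side lies in $\ker\Phi=V(Y,G)$. Conversely, all summands of $K_\alpha$ have level $\ge0$ on $X_\alpha$. Hence all summands of $g_{\alpha*}K_\alpha\otimes A^{\ge c_\alpha}_\alpha$ have level $\ge0$ on $X$, and their supports are proper subsets of $X$. By (F4), the component of $\rho_\alpha\phi$ in this complex is zero. ∎

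Suppose now that, for each face, the weights of $T_yY$ are symmetric under $\chi\mapsto-\chi$. Then $e_\lambda$ is independent of $\lambda$ up to sign, and $\Gamma_\alpha$ acts on it by a sign character $\varepsilon$. The corresponding summand in Theorem A becomes
$$(g_{\alpha*}IC_{X_\alpha}\otimes A_\alpha\otimes\varepsilon)^{\Gamma_\alpha}[-c_\alpha-\dim T].$$
This recovers the form of the decomposition in [BDIKP, HK] for these quotient stacks.

## 7. An unbalanced example: cubic threefolds

Let $G=SL_5$ act on $M=\mathbb P(\operatorname{Sym}^3\mathbb C^5)$, so that $d=10$. We take two inputs from [CGHL]. The first is Allcock's classification of closed orbits and their stabilizers. The second is the equivariant Poincaré series, in a variable $q$ of degree $2$:
$$P^G(M^{ss})\equiv1+q+2q^2+3q^3+5q^4+6q^5\pmod{q^6}.$$
There are two classes of nontrivial faces.

**The rank-one face.** Here $T=\{\operatorname{diag}(s^2,s,1,s^{-1},s^{-2})\}$ and $X_\alpha=\mathbb P^1$. The group $\Gamma_\alpha=\mathbb Z/2$ acts on $A_\alpha=\mathbb Q[u]$ by $u\mapsto-u$. There are $15$ negative weights on cubics and $10$ negative roots, so $e_\lambda$ is a nonzero multiple of $u^5$. The contribution to Theorem A is $H^*(\mathbb P^1)\otimes u^6\mathbb Q[u^2]$, which starts at $q^6$. The chordal cubic, whose stabilizer is nonabelian, lies on this face and needs no separate treatment.

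**The rank-two face.** This comes from the cubic $x_0x_1x_2+x_3^3+x_4^3$. Here $X_\alpha$ is a point, $\Gamma_\alpha=\Gamma^0_\alpha=S_3$, and
$$A_\alpha=\mathbb Q[a_0,a_1,a_2]/(a_0+a_1+a_2).$$
After cancelling the roots, the nonzero weights are $a_i,2a_i,2a_i,3a_i$ for $i=0,1,2$. So $I_\alpha$ is spanned by the symmetrizations of the multiples of $a_0^4$. Put $s_k=\sum_ia_i^k$. The identities
$$s_4=\tfrac12s_2^2,\qquad s_5=\tfrac56s_2s_3,\qquad s_6=\tfrac14s_2^3+\tfrac13s_3^2$$
show that $I_\alpha=(s_2,s_3)^2\subset\mathbb Q[s_2,s_3]$. Its Hilbert series is $q^4+q^5+O(q^6)$.

Theorem A and Poincaré duality now give the even intersection Betti numbers
$$1,\ 1,\ 2,\ 3,\ 4,\ 5,\ 4,\ 3,\ 2,\ 1,\ 1 .$$
They agree with [CGHL, Theorem 1.1], where they are obtained through Kirwan's blow-ups.

For the rank-two face, $I^8_\alpha\ne0$ while $c_\alpha=10$. So this action is not semibalanced, and hence it is neither almost balanced nor symmetric. Kiem's degree bounds impose no condition on $R^8$, which has dimension $5$, whereas $IH^8(X)$ has dimension $4$. Thus his truncation formula fails here, and the conditions defining $V(Y,G)$ remove exactly the extra dimension.
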